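\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CF}{{\mathcal F}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\hCW}{{\widehat{\mathcal W}}}
\newcommand{\SB}{{\mathscr B}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\DF}{{\mathbb F}}
\newcommand{\DQ}{{\mathbb Q}}
\newcommand{\DR}{{\mathbb R}}
\newcommand{\DZ}{{\mathbb Z}}
\newcommand{\SL}{{\operatorname{SL}}}
\newcommand{\Spec}{{\operatorname{Spec}\,}}
\newcommand{\ul}{\underline}
\newcommand{\pN}{{}^p\ul N}

\begin{document}

\title{Murphy's law for tilting characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

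\begin{abstract}
We consider the multiplicities of induced modules in the indecomposable tilting modules of $\SL_n$, for fixed $n$ and large characteristic $p$. To any geometrically irreducible variety over $\DQ$ of positive dimension we associate a rank $n$ and a linear family of pairs of alcoves. Along this family, and away from a fixed hypersurface, a single multiplicity differs from its quantum analogue precisely at the $\DF_p$-points of a birational model of the variety. This happens inside the lowest $p^2$-alcove. Conversely, in the lower half of that alcove the multiplicities along any such family are given piecewise by constructible functions over $\DZ$.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the way in which the characters of a fixed reductive group depend on the characteristic $p$. For simple modules the answer is classical. The multiplicities that determine their characters are attached to pairs of alcoves, and by Andersen, Jantzen and Soergel \cite{AJS} they are independent of $p$ once $p$ is large. The sheaves on the alcoves of Fiebig and Lanini \cite{FL} were introduced in order to study these multiplicities and the primes at which they jump. We ask the corresponding question for the multiplicities $(T(A):\nabla(B))$ in indecomposable tilting modules. For $\SL_n$ and $p>n$ these are the decomposition numbers of the symmetric groups for partitions with at most $n$ rows \cite{Do,Er}. We show that their dependence on $p$ is as complicated as the arithmetic of algebraic varieties.

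Here is our smallest example. We encode alcoves by integer vectors as in Section \ref{sec-alc}, and consider for $\SL_6$
\begin{align*}
A&=(8,\ 7,\ -3-6z_1,\ -7-6z_1,\ -8-6z_1,\ -18-6z_1-6z_2),\\
B&=(9,\ 2,\ 1-6z_1,\ -6-6z_1,\ -13-6z_1,\ -14-6z_1-6z_2),
\end{align*}
where $p\ge7$ and $1\le z_1,z_2\le p-2$. Apply to $T(A)$ the wall crossing functors with indices $3,2,4,3,1,2,5,4$, in this order. For the quantum group, $T(B)$ occurs once as a direct summand of the result. In characteristic $p$ the same is true unless
$$(2z_1+1)(2z_2+1)\equiv-1\pmod p,$$
and in that case $T(B)$ does not occur. It follows that the tilting characters in the lowest $p^2$-alcove of $\SL_6$ cannot be described by a bounded number of linear inequalities and congruences, even if these are allowed to depend on $p$ (Corollary \ref{cor-six}).

Our main result is that the hyperbola can be replaced by any variety. Let $Y$ be a geometrically irreducible variety over $\DQ$ of dimension $m-1\ge1$. We find a rank $n$, a polynomial $f\in\DZ[x_1,\dots,x_m]$ whose zero set is birational to $Y$, and alcoves $C_x$, $C'_x$ that depend affine linearly on $x\in\DZ^m$, such that
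$$(T(C_x):\nabla(C'_x))=\begin{cases}c_0&\text{if } f(x)\not\equiv0\pmod p,\\ c_1&\text{if } f(x)\equiv0\pmod p.\end{cases}$$
Here $c_0$ is the quantum multiplicity and $c_1>c_0$. The formula holds for all large $p$ and all $x$ with $x/p$ in a fixed open ball, apart from the zeros modulo $p$ of a fixed polynomial prime to $f$. All weights lie in the lowest $p^2$-alcove (Theorem \ref{thm-main}). For multiplicities of direct summands under wall crossing we obtain a formula without such exceptions (Theorem \ref{thm-poly}). The number of exceptional members of a family can, for example, count the points of an elliptic curve, or detect whether $p$ is of the form $a^2+27b^2$.

We also show that nothing worse can happen. Along the translates of a fixed pair of alcoves, and in the lower half of the lowest $p^2$-alcove, the multiplicity is given piecewise by constructible functions on an affine space over $\DZ$ that do not depend on $p$ (Proposition \ref{prop-constr}). This is the form in which independence of $p$ survives for tilting modules, and Theorem \ref{thm-main} shows that ``constructible'' cannot be replaced by ``linear''.

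Let us compare this with earlier work. The quantum multiplicities were determined by Soergel \cite{So1,So2}, and Andersen \cite{An} conjectured that they agree with the modular ones in the lowest $p^2$-alcove. Lusztig and Williamson \cite{LuW} made this the first step of a conjectural sequence of ``generations''. For $\SL_3$ they predicted the second step by a rule that makes sense with other integers in place of $p$. Speyer and Williamson have recently announced counterexamples to Andersen's conjecture. We know these only from the account in \cite{MR}, which stresses that they have no arithmetic component and seem to be corrected by the next generation. So the failure of Andersen's conjecture is not new. What is new is that the failure is arithmetic, and universally so, for a fixed group and arbitrarily large $p$. In Williamson's counterexamples to the expected bound in Lusztig's conjecture \cite{Wi}, by contrast, each group has only finitely many exceptional primes. Our title is borrowed from Vakil \cite{Va}.

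The proof rests on the character formula of Riche and Williamson \cite{RW} and on the formula of He and Williamson \cite{HW} for intersection forms. The idea of making an intersection form carry out a prescribed computation in a nil Hecke ring is taken from \cite{Wi}. Our input consists of two constructions. First, a gallery of length $2z+2$ along a wall of the dominant chamber of $\SL_3$ yields a homology class on the finite flag variety whose two coefficients have ratio $(z+1)/z$. Second, finitely many wall crossings couple several such classes so that they evaluate a polynomial in these ratios. Note that $n$ grows with the complexity of $Y$. We do not know whether one group suffices for all $Y$, and our results say nothing new about the bound in Lusztig's conjecture.

\section{Alcove geometry}\label{sec-alc}

In this section we fix coordinates for the alcoves of type $A_{n-1}$, $n\ge3$. Then we compare an arbitrary subexpression of a reduced expression with the full one.

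\subsection{Alcoves}
An {\em alcove} is a vector $A=(A_1,\dots,A_n)\in\DZ^n$ whose entries are pairwise incongruent modulo $n$. It stands for the component containing $A/n$ of the complement of the hyperplanes $v_a-v_b\in\DZ$. We call $A$ {\em dominant} if $A_1>\dots>A_n$, and a {\em base alcove} if, in addition, its entries are consecutive. For $i\in\DZ/n$ let $s_i$ be the permutation of $\DZ$ that exchanges $k$ and $k+1$ for all $k\equiv i$. We obtain $As_i$ by applying $s_i$ to each entry.

The alcoves with a given sum of entries form a principal homogeneous set for the affine Weyl group $\hCW=\langle s_i\rangle$. Exactly one of them is a base alcove $A_e$, and $w\mapsto A_ew$ transports the length function $\ell$ and the Bruhat order. Alcoves that we compare always have the same sum. The left cosets of the finite Weyl group arise by permuting entries, and the dominant alcoves are their minimal elements. If $A_a\equiv i$ and $A_b\equiv i+1$, then
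\begin{equation}\label{eq-up}
As_i>A\iff A_a>A_b,\ \text{ or }\ A_b=A_a+1\text{ and }a>b.
\end{equation}
We say that the integer $i+nq$ with $1\le i\le n$ has {\em position} $i$ and {\em level} $q$. The subgroup $\CW_0=\langle s_1,\dots,s_{n-1}\rangle$ permutes the positions and preserves the levels.

\subsection{Paths}
Let $\ul w=(i_1,\dots,i_l)$ be an expression. A {\em path} (or subexpression) is a sequence $A_e=B^0,B^1,\dots,B^l$ with $B^r\in\{B^{r-1},B^{r-1}s_{i_r}\}$. The $r$-th step has type U or D according to whether $B^{r-1}s_{i_r}$ is larger or smaller than $B^{r-1}$. We append $1$ if the letter is taken and $0$ if it is omitted. The {\em defect} is $\#\mathrm{U0}-\#\mathrm{D0}$, and we call $\#\mathrm{U0}+\#\mathrm{D1}$ the {\em cost}. Counting steps gives
\begin{equation}\label{eq-cost}
\text{defect}=\ell(B^l)-l+2\cdot\text{cost}.
\end{equation}
A path is {\em dominant} if $B^{r-1}$ and $B^{r-1}s_{i_r}$ are dominant for all $r$. If $\ul w$ is a reduced expression of a dominant alcove, then the {\em main path}, which takes every letter, is dominant. It is the only path of cost $0$.

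\subsection{Comparison with the main path}
For $1\le k<n$ and $i\in\DZ$ set
$$h_{k,i}(A)=\sum\lfloor(A_a-i-1)/n\rfloor,$$
where the sum runs over the $k$ largest entries of $A$. So $h_{k,0}(A)$ is the sum of their levels, and $\sum_{i=0}^{n-1}h_{k,i}(A)+kn$ is their sum.

\begin{lemma}\label{lemma-mono}
Let $(A^r)$ be the main path of a reduced expression of a dominant alcove, and let $(B^r)$ be any path.
\begin{enumerate}
\item We have $h_{k,i}(B^r)\le h_{k,i}(A^r)$ for all $k,i,r$. In particular, the entries of $B^r$ lie between $A^r_n$ and $A^r_1$.
\item Suppose that $(B^r)$ omits a letter at which the main path raises one of its first $k$ entries and lowers one of the others. Then $h_{k,i}(B^l)<h_{k,i}(A^l)$ for some $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $k$ and drop it from the notation. The difference $\epsilon_i=h_{i-1}-h_i$ is $1$ if one of the $k$ largest entries is congruent to $i$, and $0$ otherwise. Hence $h_i\le\min(h_{i-1},h_{i+1}+1)$, with equality unless $(\epsilon_i,\epsilon_{i+1})=(1,0)$. The letter $s_i$ changes $h_j$ only for $j\equiv i$.

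(1) Let $s_i$ be the $r$-th letter. In $A^r$ the entry congruent to $i+1$ exceeds the entry congruent to $i$, so the above equality holds for $A^r$. The inequalities follow by induction on $r$. The last claim follows by summing over $i$ for $k=1$ and $k=n-1$.

(2) After the omitted letter the functions $h(B^r)$ and $h(A^r)$ differ. Suppose that they differ at time $r-1$ and agree at time $r$, and let $s_i$ be the $r$-th letter. Then at time $r-1$ they differ only at the indices congruent to $i$. By (1) this forces $(\epsilon_i,\epsilon_{i+1})=(0,1)$ for $A^{r-1}$. This is impossible, as in $A^{r-1}$ the entry congruent to $i$ exceeds the entry congruent to $i+1$.
\end{proof}

\section{Tilting modules and intersection forms}

We now recall how tilting characters are expressed in the antispherical module. Then we reduce certain multiplicities to the rank of a matrix that is computed in the nil Hecke ring.

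\subsection{The antispherical module}
Let $p>n$, and consider $\SL_n$ over an algebraically closed field of characteristic $p$. A dominant alcove $A$ determines a unique weight $\lambda$ in the principal block with $(\lambda+\rho)/p$ in the alcove of $A/n$. We denote by $\nabla(A)$ and $T(A)$ the induced and the indecomposable tilting module with this highest weight. If the levels of the entries of $A$ lie in a set of $L$ consecutive integers, then $\langle\lambda+\rho,\alpha_0^\vee\rangle<pL$ for the highest coroot $\alpha_0^\vee$. So $\lambda$ lies in the lowest $p^2$-alcove if $L\le p$.

The antispherical module has a standard basis $N_A$ and a $p$-canonical basis $\pN_A=\sum_B{}^pn_{B,A}N_B$, both indexed by the dominant alcoves. For an expression $\ul w$ set $\ul H_{\ul w}=\prod_r(H_{s_{i_r}}+v)$ and $N_{\ul w}=N_{A_e}\ul H_{\ul w}$. Then $N_{\ul w}=\sum v^{\text{defect}}N_{B^l}$, the sum running over the dominant paths. The ${}^pn_{B,A}$ have non-negative coefficients, and so do the coefficients of $\pN_A\ul H_{\ul w}$ in the $p$-canonical basis. By \cite{RW} (and \cite{AMRW} for all types),
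$$(T(A):\nabla(B))={}^pn_{B,A}(1).$$
The wall crossing functor $\Theta_i$ acts on characters as $H_{s_i}+v$ does at $v=1$.\footnote{The labelling of the walls by $\DZ/n$ depends on the sum of the entries. We use the labelling of the alcove at hand.} We write $\Theta_{\ul w}=\Theta_{i_l}\cdots\Theta_{i_1}$. In characteristic $0$ the $p$-canonical basis becomes the Kazhdan--Lusztig basis. It gives the quantum multiplicities $n_{B,A}(1)\le{}^pn_{B,A}(1)$ by \cite{So1,So2}.

\subsection{The nil Hecke ring}
Let $\xi_i$, $i\in\DZ/n$, be variables that are permuted by $\hCW$, and set $\alpha_i=\xi_{i+1}-\xi_i$. Let $\bM$ be the free abelian group with basis $[A]$, where $A$ runs over all alcoves with a given sum. It is a right module for the nil Hecke ring. We have $[A_e]\xi_i=0$, and $[A]\partial_i$ is $[As_i]$ if $As_i>A$ and $0$ otherwise. Moreover,
\begin{equation}\label{eq-nil}
\partial_if=s_i(f)\partial_i+(f-s_i(f))/\alpha_i
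\end{equation}
for polynomials $f$. In particular, $[A]\xi_i$ is a combination of alcoves smaller than $A$.

For paths $e,e'$ without steps of type D1 define $f(e,e')=f_1\cdots f_l$. Here $f_r=\alpha_{i_r}$ if both paths have type U0 at step $r$, $f_r=1$ if exactly one of them has, and $f_r=\partial_{i_r}$ otherwise.

\begin{proposition}\label{prop-rank}
Let $B$ be dominant. Suppose that all dominant paths for $\ul w$ that end in $B$ have defect $\ge0$, and that those of defect $0$ have no step of type {\rm D1}. For two of the latter let $\langle e,e'\rangle\in\DZ$ be the coefficient of $[B]$ in $[A_e]f(e,e')$. Then the coefficient of $\pN_B$ in $N_{\ul w}$ is the rank of the matrix $(\langle e,e'\rangle)$ over $\DF_p$.
\end{proposition}

\begin{proof}
We work in the Hecke category \cite{EW}, with indecomposable objects $\SB_C$ and Bott--Samelson objects $\SB_{\ul w}$. Let $V(\ul w,B)$ be the module of morphisms $\SB_{\ul w}\to\SB_B$ modulo those that factor through objects $\SB_C$ with $C\not\ge B$. It has a basis of light leaves, indexed by the paths ending in $B$ and graded by the defect. The coefficient in question is the graded rank of the intersection form on $V(\ul w,B)$. Let $V_0$ be spanned by the morphisms that factor through objects $\SB_C$ with $C$ not dominant. These objects form a right tensor ideal, and $V_0$ lies in the radical of the form.

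The leaves of the dominant paths generate $V(\ul w,B)/V_0$. This is the spanning half of the light leaves theorem of \cite{LiW} (see also \cite[Section 4.5]{RW}), and we recall why it holds over any field. Let $s$ be a further letter, $C<Cs$ and $B\in\{C,Cs\}$. The inductive construction of the leaves gives a submodule of $V(\ul ws,B)$ that is the image of $V(\ul w,C)$, and the quotient is the image of $V(\ul w,Cs)$. Both maps tensor with $\SB_s$ and compose with a fixed morphism, so they respect $V_0$. If $C$ and $Cs$ are dominant, we conclude by induction. Otherwise $B=C$ and $Cs$ is not dominant. Then every leaf factors through $\SB_{Cs}\SB_s$ or through $\SB_C\SB_s$. The latter is isomorphic to $\SB_{Cs}$ modulo objects $\SB_{C'}$ with $C'\not\ge C$. So $V(\ul ws,B)=V_0$.

The form pairs opposite degrees, so only the dominant leaves of defect $0$ contribute. By \cite[Theorem 5.1]{HW}, the pairing of two leaves without steps of type D1 is the coefficient of $\partial_B$ in $f(e,e')$. This is $\langle e,e'\rangle$.
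\end{proof}

\section{Blocks}

In this section we first study one gallery for $n=3$. Then we stack $d$ such galleries and show that, for our purposes, they do not interact. This is a path version of truncation to a Levi subgroup \cite{Do}.

\subsection{A gallery along a wall}
Let $n=3$ and $z\ge1$. Define
$$E=(4,2,3-3z),\qquad O=Es_2s_1s_0=(5,4,-3z),\qquad Q=Es_1,$$
and $X_i=[Es_i]$ for $i=1,2$. Let $\bM_<\subset\bM$ be spanned by the alcoves in the cosets $C\CW_0$ with $\ell(C)<\ell(E)$. It is stable under $\partial_1$, $\partial_2$ and the $\xi_i$, and it contains $[E]\xi_i$.

\begin{lemma}\label{lemma-block}
The alcove $O$ has a unique reduced expression, of length $2z+2$.
\begin{enumerate}
\item The dominant paths of cost $1$ are $e_1,\dots,e_z$, where $e_k$ has type {\rm U0} at step $2k+2$. The path $e_z$ ends in $Es_2s_1$ and the others end in $Q$.
\item Modulo $\bM_<$, the class $[A_e]f(e_k,e_l)$ equals
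$$P_{kl}=\begin{cases}-2X_1-X_2&\text{if }k=l=z,\\-2X_1&\text{if }k=l<z,\\X_1&\text{if }|k-l|=1,\\0&\text{otherwise.}\end{cases}$$
\end{enumerate}
\end{lemma}

\begin{proof}
We add $z-2$ to all entries and to the indices of all letters. Let the $r$-th letter be $s_{-r}$. Starting from $C^0=(2,1,0)$ we obtain
$$C^{2m}=(m+2,m+1,-2m),\qquad C^{2m+1}=(m+3,m+1,-2m-1).$$
Then $E=C^{2z-1}$ and $O=C^{2z+2}$. All steps go up and no braid relation applies, so this is the unique reduced expression.

(1) A path of cost $1$ has one step of type U0, and all later steps have type U1 or D0. If it omits the letter $2m+1$, then the next letter exchanges the first two entries of $C^{2m}$, so the path is not dominant. Suppose it omits the letter $2m$, where $m\le z$. The next letter leads to $Q^m=(m+3,m-1,1-2m)$. The letter $2m+2$ then lowers the second entry and raises the third. For $m=1$ it exchanges them, and the path is not dominant. For $m\ge2$ the step has type D0. Each further pair of letters leads from $Q^m$ to $Q^{m+1}$ by two steps of type U1, and $Q^z=Q$. Finally, omitting the last letter gives $e_z$.

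(2) Let $k<l$. After $2k+3$ factors we reach $[Q^{k+1}]$. If $l>k+1$, the next factor kills this class. If $l=k+1$, the next factor is $1$ and the remaining ones lead to $[Q]=X_1$.

Let $k=l$, and let $t,s,u$ be the letters $2k,2k+1,2k+2$. By (\ref{eq-nil}),
$$\partial_t\partial_s\alpha_u=ts(\alpha_u)\,\partial_t\partial_s-2\partial_s-\partial_t.$$
This operator is applied to $[C^{2k-1}]$. For $k=z$ we obtain $-2X_1-X_2$ modulo $\bM_<$. For $k<z$ the next two factors are $\partial_t\partial_s$. They kill the first and the last term and leave $-2[C^{2k-1}sts]=-2[Q^{k+1}]$. The remaining factors lead to $-2X_1$.
\end{proof}

The involution $(A_1,A_2,A_3)\mapsto(4-A_3,4-A_2,4-A_1)$ fixes $s_0$ and exchanges $s_1$ and $s_2$. Applying it to $E$, $O$ and $Q$ gives a mirror image of Lemma \ref{lemma-block}, with $X_1$ and $X_2$ exchanged.

\begin{definition}
A {\em block} is an integer $z\ge1$ together with a choice of the {\em standard} or the {\em mirrored} triple $E,O,Q$. Its {\em open} and {\em closed classes} are $\frac{z+1}zX_1+X_2$ and $X_1$ in the standard case, and $X_1+\frac{z+1}zX_2$ and $X_2$ in the mirrored case.
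\end{definition}

\begin{remark}\label{rem-diag}
The Cartan matrix of type $A_z$ factors as $L\operatorname{diag}(\frac21,\frac32,\dots,\frac{z+1}z)L^{\mathrm t}$ with $L$ lower unitriangular, and $L$ fixes the last basis vector. Let $z\le p-2$. Then $-L^{-1}P(L^{-1})^{\mathrm t}$ is defined over $\DF_p$ and diagonal. Its last entry is the open class, and its other $z-1$ entries are non-zero multiples of the closed class.
\end{remark}

\subsection{Stacking blocks}
Let $d\ge2$ and $n=3d$, and fix $d$ blocks with data $z_j,E_j,O_j,Q_j$. In a standard block the levels of $E$ and $Q$ are $(1,0,-z)$ and those of $O$ are $(1,1,-z-1)$. In a mirrored block they are $(z,0,-1)$ and $(z+1,-1,-1)$. So the levels in block $j$ lie in a set of $z_j+3$ consecutive integers. We shift these sets by integers $q_j$, with $q_1=0$, so that they become disjoint, adjacent and decreasing in $j$. Define
$$\iota_j(i+3q)=3(j-1)+i+n(q+q_j)\qquad(1\le i\le3),$$
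and let $\iota(D_1,\dots,D_d)\in\DZ^n$ be the concatenation of the triples $\iota_j(D_j)$.

For $I\subset\{1,\dots,d\}$ let $A(I)=\iota(D_1,\dots,D_d)$, with $D_j=Q_j$ for $j\in I$ and $D_j=O_j$ otherwise. This alcove is dominant. Fix any reduced expression $\ul w_I$ of it. A letter of $\ul w_I$ is an {\em inner letter of block $j$} if the main path moves two entries of the $j$-th triple there. The remaining letters are called {\em outer}.

\begin{lemma}\label{lemma-stack}
The inner letters of block $j$ can be identified with a reduced expression of $D_j$ in such a way that the following holds.
\begin{enumerate}
\item A path whose endpoint $C$ satisfies $h_{3j,0}(C)=h_{3j,0}(A(I))$ for all $j<d$ takes every outer letter.
\item The paths that take every outer letter correspond to $d$-tuples of paths for the blocks. The endpoints correspond under $\iota$, the inner steps have the same types on both sides, and the outer steps have type {\rm U1}. Such a path is dominant if and only if its $d$ components are.
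\item Consider a product with one factor $\partial_i$, $\alpha_i$ or $1$ for each letter $i$ of $\ul w_I$, where each outer letter contributes $\partial_i$. Let it be followed by further factors $\partial_{3j-2}$, $\partial_{3j-1}$ and $\xi_i$, and apply it to $[A_e]$. If $C=\iota(C_1,\dots,C_d)$ is as in {\rm(1)}, then the coefficient of $[C]$ is the product over $j$ of the coefficients of $[C_j]$ in the corresponding expressions for the blocks.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $k=3j$. The $k$ largest entries of $A(I)$ have positions $1,\dots,k$. So $h_{k,i}(A(I))=h_{k,0}(A(I))-\min(i,k)$ for $0\le i\le n$, and this is the smallest value compatible with the value at $i=0$. By Lemma \ref{lemma-mono}, (1), the functions $h_k(C)$ and $h_k(A(I))$ agree. Now apply Lemma \ref{lemma-mono}, (2).

(2) Let $Z_j^r$ be the set of integers congruent to an entry of the $j$-th triple of the main path at time $r$. Inner letters do not change these sets. An outer letter maps $Z_j^{r-1}$ to $Z_j^r$ and is increasing on it. Going backwards from $\iota_j$ we obtain increasing bijections $\phi_j^r\colon\DZ\to Z_j^r$. They are unchanged at inner letters, and satisfy $\phi_j^r=s_i\phi_j^{r-1}$ at an outer letter $s_i$. Under $\phi_j^r$ an inner letter of block $j$ becomes a simple reflection for $n=3$, and by (\ref{eq-up}) the types are preserved. The $j$-th triple of $A_e$ pulls back to a base alcove. This gives the reduced expression of $D_j$ and the correspondence of paths.

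By Lemma \ref{lemma-mono}, (1), for $n=3$, each triple of such a path stays between the extreme entries of the same triple of the main path. So all entries of the $j$-th triple exceed all entries of the next one. This proves the claims on outer steps and on dominance.

(3) Move all polynomials to the left using (\ref{eq-nil}). A term in which an outer $\partial_i$ has been deleted does not contribute, by (1) and because $\CW_0$ preserves the functions $h_{k,0}$. In the other terms an outer letter only renames the variables, in accordance with the $\phi_j^r$. An inner letter of block $j$ acts on the three variables of this block only. So the coefficients factor. By (2), a subword containing all outer letters is reduced if and only if its $d$ components are.
\end{proof}

\section{Wall crossing}

We keep the $d$ blocks and assume $p>n$ and $z_j\le p-2$ for all $j$. We couple neighbouring blocks by a short expression $\ul m$ and compute the resulting intersection form. Then we pass from Bott--Samelson objects to indecomposable ones.

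\subsection{The coupling expression}
Set $l_j=3j-2$, $r_j=3j-1$ and $c_j=3j$. Let $K_j=(c_j,r_j,l_{j+1},c_j)$ and
$$\ul m=(K_1,\dots,K_{d-1},\ l_1,r_1,\dots,l_{d-1},r_{d-1},\ r_d,l_d).$$
This expression has length $6d-4$. Define $E=\iota(E_1,\dots,E_d)$ and
$$B=\iota(E_1s_1s_2s_1,\dots,E_ds_1s_2s_1).$$
The levels of $E$ are strictly decreasing. So all alcoves in $E\CW_0$ are dominant. For such an alcove, $s_i\in\CW_0$ goes up if and only if the entry in position $i$ exceeds the entry in position $i+1$. We have $\ell(B)=\ell(E)+3d$, and $\ell(A(I))=\ell(E)+3d-2|I|$ by Lemma \ref{lemma-stack}.

\begin{lemma}\label{lemma-paths}
Every dominant path for $(\ul w_I,\ul m)$ that ends in $B$ has defect $\ge0$. Those of defect $0$ are obtained as follows. Choose a path $e_{k_j}$ in each block $j\notin I$ and the main path in each block $j\in I$. Then omit all letters $c_j$ of $\ul m$, and give type {\rm U1} or {\rm D0} to its other letters.
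\end{lemma}

\begin{proof}
By (\ref{eq-cost}) the defect is $2(\text{cost}-(d-|I|)-2(d-1))$. At the end of $\ul w_I$ the path lies in $E\CW_0$. By Lemma \ref{lemma-stack} its first part consists of paths for the blocks that end in $E_j\CW_0$. Since $O_j\notin E_j\CW_0$, each block $j\notin I$ costs at least $1$.

Before and after $\ul m$ the $3j$ largest entries occupy the first $3j$ positions, and only the two letters $c_j$ can change this. If the first $c_j$ is omitted, then so is the second, and both have type U0. Suppose the first $c_j$ is taken. Then the second must undo the exchange, so it has type D1. For this the two exchanged entries must stay in place, so $r_j$ and $l_{j+1}$ have type U0. Hence $K_j$ costs at least $2$, and at least $3$ unless both letters $c_j$ are omitted.

So the defect is non-negative, and by Lemma \ref{lemma-block} it vanishes only for the listed paths. These do end in $B$, as the letters of $\ul m$ in each block contain $l_j,r_j,l_j$ or $r_j,l_j,r_j$ as a subword.
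\end{proof}

\subsection{The intersection form}
For classes $\chi_j=a_jX_1+b_jX_2$ in the blocks define the multilinear form
\begin{equation}\label{eq-phi}
\Phi(\chi_1,\dots,\chi_d)=\sum_{j\in\{0,2,3,\dots,d\}}b_1\cdots b_j\,a_{j+1}\cdots a_d.
\end{equation}
For $J\subset\{1,\dots,d\}$ evaluate $\Phi$ on the closed classes for $j\in J$ and on the open classes for $j\notin J$. Set $\delta_J=1$ if the result is non-zero in $\DF_p$, and $\delta_J=0$ otherwise. For $I\subset J$ set $c_{I,J}=\prod_{j\in J\setminus I}(z_j-1)$.

\begin{lemma}\label{lemma-form}
\begin{enumerate}
\item For $I\subset J$ the coefficient of $\pN_{A(J)}$ in $N_{\ul w_I}$ is $c_{I,J}$.
\item The coefficient of $\pN_B$ in $N_{\ul w_I}\ul H_{\ul m}$ is $\sum_{J\supset I}c_{I,J}\delta_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{lemma-stack}, a dominant path ending in $A(J)$ has cost at least $|J\setminus I|$, hence defect $\ge0$. It has defect $0$ if and only if it uses one of $e_1,\dots,e_{z_j-1}$ in each block $j\in J\setminus I$ and the main path in the other blocks. By Lemmas \ref{lemma-block} and \ref{lemma-stack} the matrix in Proposition \ref{prop-rank} is, up to sign, the tensor product of the Cartan matrices of types $A_{z_j-1}$. Their determinants $z_j$ are non-zero in $\DF_p$.

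(2) We apply Proposition \ref{prop-rank} to the paths in Lemma \ref{lemma-paths}. By Lemma \ref{lemma-stack}, (3), the part $\ul w_I$ supplies the class $\chi_j=P_{k_jk'_j}$ in each block $j\notin I$, and the closed class in each block $j\in I$. We claim that $\ul m$ turns these classes into $\Phi(\chi_1,\dots,\chi_d)$.

In each block set $\omega_1=-\xi_1$ and $\omega_2=\xi_3$. Then $\alpha_{c_j}=-(\omega_2+\omega_1')$, where the prime refers to block $j+1$ and the other symbols to block $j$. So $K_j$ contributes
$$(\omega_2+\omega'_1)\,\partial_2\partial'_1\,(\omega_2+\omega_1').$$
For reasons of length, the first and the last block must receive exactly one factor $\omega$, and every other block exactly two. By induction on $j$, each $K_j$ gives one factor to either side. So we can replace its contribution by $R_0L'_1+R_1L'_0$, where
$$R_0=\omega_2\partial_2,\quad R_1=\partial_2\omega_2,\quad L_0=\omega_1\partial_1,\quad L_1=\partial_1\omega_1.$$
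For $\chi=aX_1+bX_2$, formula (\ref{eq-nil}) gives modulo $\bM_<$
$$\chi L_0=aX_1,\quad\chi L_1=b(X_1+X_2),\quad\chi R_0=bX_2,\quad\chi R_1=a(X_1+X_2).$$
The last two letters of block $j$ extract the coefficient of $X_2$ if $j<d$, and that of $X_1$ if $j=d$. Hence the blocks contribute the following factors:
$$\begin{array}{l|cccc}
j=1&R_0\mapsto b_1&R_1\mapsto a_1&&\\
1<j<d&L_0R_0\mapsto0&L_0R_1\mapsto a_j&L_1R_0\mapsto b_j&L_1R_1\mapsto b_j\\
j=d&L_0\mapsto a_d&L_1\mapsto b_d&&
\end{array}$$
Once a block receives $L_0$, all later blocks must do so. Summing over the first block where this happens, if any, gives (\ref{eq-phi}). This proves the claim.

As $\Phi$ is multilinear, the tensor product of the base changes in Remark \ref{rem-diag} makes the matrix diagonal. The diagonal entry with index $(k_j)$ is non-zero if and only if $\delta_J=1$ for $J=I\cup\{j\notin I\mid k_j<z_j\}$. Each $J\supset I$ arises $c_{I,J}$ times.
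\end{proof}

\subsection{Indecomposable tilting modules}
Set $A=A(\emptyset)$.

\begin{proposition}\label{prop-mult}
The multiplicity of $T(B)$ as a direct summand of $\Theta_{\ul m}T(A)$ is $\delta_\emptyset$.
\end{proposition}

\begin{proof}
Let $N$ be a $\DZ_{\ge0}[v^{\pm1}]$-combination of $p$-canonical basis elements. Denote by $\kappa(N)$ the constant term of the coefficient of $N_B$ in $N\ul H_{\ul m}$, and by $\mu(N)$ the constant term of the coefficient of $\pN_B$. Both functions are additive, and $0\le\mu\le\kappa$.

We first show that $\kappa(\pN_{A(J)})\ge1$. Let $A'$ be the endpoint of the path for $\ul w_J$ that uses $e_{z_j}$ for $j\notin J$ and the main path for $j\in J$. Its defect is $e=d-|J|=\ell(A(J))-\ell(A')$, so $v^eN_{A'}$ occurs in $N_{\ul w_J}$. Every summand $v^k\,\pN_C$ of $N_{\ul w_J}$ other than $\pN_{A(J)}$ satisfies $|k|<\ell(A(J))-\ell(C)$. To see this, apply the character $H_s\mapsto v^{-1}$ to the decomposition of $\ul H_{\ul w_J}$ and note that $(v+v^{-1})^{\ell(A(J))}$ has extreme coefficients $1$. Moreover, ${}^pn_{A',C}$ has degree at most $\ell(C)-\ell(A')$. So $v^eN_{A'}$ occurs in $\pN_{A(J)}$. By Lemma \ref{lemma-paths} the path continues through $\ul m$ to $B$ with total defect $0$. Hence $\kappa(\pN_{A(J)})\ge1$.

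By Lemma \ref{lemma-form}, (1), we can write $N_{\ul w_I}=\sum_{J\supset I}c_{I,J}\,\pN_{A(J)}+N'$ with $N'$ a non-negative combination. Lemma \ref{lemma-paths} gives
$$\kappa(N_{\ul w_I})=\prod_{j\notin I}z_j=\sum_{J\supset I}c_{I,J}.$$
So $\kappa(N')=0$, and hence $\mu(N')=0$. Now Lemma \ref{lemma-form}, (2), reads
$$\sum_{J\supset I}c_{I,J}\,\mu(\pN_{A(J)})=\sum_{J\supset I}c_{I,J}\,\delta_J.$$
Descending induction on $I$ yields $\mu(\pN_{A(I)})=\delta_I$. By Lemma \ref{lemma-form}, (2), the coefficient of $\pN_B$ in $\pN_A\ul H_{\ul m}$ involves no other power of $v$. It remains to set $v=1$.
\end{proof}

The same proof works in characteristic $0$. There $\Phi$ is positive on the open classes, so the quantum multiplicity is always $1$.

\subsection{Families}
We now fix $d$ and the choice of standard and mirrored blocks, and let $z=(z_1,\dots,z_d)$ vary. The lists of levels above show that
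$$A=A^\circ+n\gamma(z),\qquad B=B^\circ+n\gamma(z)$$
for fixed alcoves $A^\circ,B^\circ$ and an affine linear map $\gamma\colon\DZ^d\to\DZ^n$. Let $\CF$ be the set of alcoves $C$ such that, for each $k$, the sum of the levels of the first $k$ entries of $C$ lies between the corresponding sums for $B^\circ$ and $A^\circ$. It is finite and stable under $\CW_0$. Define the matrix
$$\Delta(z,p)=\big((T(C+n\gamma(z)):\nabla(C'+n\gamma(z)))\big)_{C,C'\in\CF},$$
where an entry is $0$ unless both alcoves are dominant. Its size does not depend on $z$ or $p$. All weights in it lie in the lowest $p^2$-alcove if $\sum_j(z_j+3)\le p$.

\begin{lemma}\label{lemma-local}
The multiplicity in Proposition \ref{prop-mult} is determined by the matrix $\Delta(z,p)$, by a rule that does not depend on $z$ or $p$.
\end{lemma}

\begin{proof}
The diagonal of the matrix shows which alcoves of $\CF+n\gamma(z)$ are dominant. The letters of $\ul m$ lie in $\CW_0$. So the row of $A^\circ$ determines the $\nabla$-multiplicities of $\Theta_{\ul m}T(A)$ at all these alcoves. By Lemma \ref{lemma-mono}, every summand $T(C)$ satisfies $h_{k,0}(C)\le h_{k,0}(A)$ for all $k$. If $C$ is not in $\CF+n\gamma(z)$, then $h_{k,0}(C)<h_{k,0}(B)$ for some $k$, so $T(C)$ has no $\nabla$-factor in this set. The multiplicities of the remaining summands are found by inverting the dominant part of $\Delta(z,p)$, which is unitriangular.
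\end{proof}

\section{Sheaves on moment graphs}

In this section $n\ge3$ is arbitrary. We show that the multiplicities along the translates of a fixed pair of alcoves are of an algebraic nature. The observation that translated Bruhat intervals stabilize is the one behind Lanini's stable moment graph \cite{La}. Here we keep track of the way in which the labels move.

A function on $\Spec\DZ[t_1,\dots,t_n]$ is called {\em constructible} if it takes finitely many values and has constructible fibres. A vector $\gamma\in\DZ^n$ defines a $\DQ$-point of this scheme, and an $\DF_p$-point for every $p$.

\begin{proposition}\label{prop-constr}
Let $A$ and $B$ be alcoves. There are finitely many affine linear forms on $\DZ^n$, and a constructible function $m_\sigma$ for each vector $\sigma$ of signs $+,0,-$ of these forms, with the following property. Let $\gamma\in\DZ^n$ have sign vector $\sigma$, and suppose that $A'=A+n\gamma$ and $B'=B+n\gamma$ are dominant.
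\begin{enumerate}
\item The quantum multiplicity $n_{B',A'}(1)$ is the value of $m_\sigma$ at the $\DQ$-point $\gamma$.
\item If $p>n$ and $A'_1-A'_n<np/2$, then $(T(A'):\nabla(B'))$ is the value of $m_\sigma$ at the $\DF_p$-point $\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
The edges of the moment graph join alcoves that differ by a substitution $(C_a,C_b)\mapsto(C_b+kn,C_a-kn)$. Such an edge has the label $\varepsilon_a-\varepsilon_b-k\delta$, and it is directed away from the side of the hyperplane that contains $A_e$.

Each alcove in the Bruhat interval $[B',A']$ is a permutation of a dominant alcove $C$ in this interval. By Lemma \ref{lemma-mono} the partial sums of $C-n\gamma$ lie between those of $B$ and $A$. So $C-n\gamma$ belongs to a finite set that does not depend on $\gamma$. For the permutations of these finitely many translates, the signs of finitely many affine linear forms in $\gamma$ decide whether two of them coincide, whether they are joined by an edge, and how this edge is directed. The directed edges generate the Bruhat order. Hence, for fixed $\sigma$, the interval $[B',A']$ is a fixed directed graph whose labels are affine linear in $\gamma$.

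We have ${}^pn_{B',A'}(1)=\sum_w\operatorname{sgn}(w)\,{}^ph_{wB',A'}(1)$, where $w$ runs over the permutations of the entries. Here ${}^ph_{C,A'}(1)$ is the rank at $C$ of the indecomposable parity sheaf for $A'$ \cite{RW}. By \cite{FW}, this is the rank of the stalk of the Braden--MacPherson sheaf \cite{BM}, provided that the labels of any two adjacent edges of $\{\le A'\}$ are linearly independent over the field of coefficients. This always holds over $\DQ$. Under the assumption in (2) it holds over $\DF_p$, as Lemma \ref{lemma-mono} gives $|k|<p/2$ for all labels.

The Braden--MacPherson algorithm computes these stalks from the labelled graph $[B',A']$. Their generators have degree bounded in terms of $\ell(A')-\ell(B')$, which does not depend on $\gamma$. Truncated at this degree, the algorithm is a bounded number of Gaussian eliminations that can be run for $\gamma$ in any field. Each branching depends on the vanishing of a polynomial in $\gamma$ with integer coefficients. So the result is a constructible function.
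\end{proof}

\section{Tilting characters and varieties}

We now combine the previous sections. We start with two blocks. Then we program the form $\Phi$ to evaluate a given polynomial, and finally we prove the main result.

\subsection{The group $\SL_6$}
For two standard blocks, $A$, $B$ and $\ul m$ are as in the introduction. The value of $\Phi$ on the open classes is
$$\frac{(z_1+1)(z_2+1)}{z_1z_2}+1=\frac{(2z_1+1)(2z_2+1)+1}{2z_1z_2}.$$
So Proposition \ref{prop-mult} proves the statement made there. Let us call the intersection of a convex subset of $\DR^2$ with a coset of a sublattice of $\DZ^2$ a {\em cell}.

\begin{corollary}\label{cor-six}
Let $p\ge7$. Suppose that the set of all $z$ with $z_1,z_2\ge1$ and $z_1+z_2\le p-6$ is divided into cells on each of which $\Delta(z,p)$ is constant. Then there are at least $(p-23)/8$ cells.
\end{corollary}

\begin{proof}
The congruence $(2z_1+1)(2z_2+1)\equiv-1$ has $p-3$ solutions with $1\le z_i\le p-2$. They are permuted by $z_i\mapsto p-1-z_i$, so at least half of them satisfy $z_1+z_2\le p-1$. A line meets the hyperbola in at most two points. So at least $(p-23)/2$ solutions satisfy $z_1+z_2\le p-6$. By Lemma \ref{lemma-local}, a cell that contains a solution consists of solutions. Among any five points of a cell, two are congruent modulo twice the sublattice, and their midpoint lies in the cell. This would give three collinear solutions. So such a cell has at most four points.
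\end{proof}

\subsection{Polynomials}

\begin{definition}
We call a non-zero polynomial $g\in\DZ[t_1,\dots,t_m]$ {\em positive} if its coefficients are non-negative and every divisor of a monomial occurring in $g$ occurs in $g$ as well.
\end{definition}

\begin{lemma}\label{lemma-pos}
Let $g\in\DQ[t_1,\dots,t_m]$ have degree $D\ge1$. After an affine change of coordinates over $\DQ$ and multiplication by a non-zero scalar, all its coefficients in degrees $\le D$ are positive integers.
\end{lemma}

\begin{proof}
We can assume that the leading form of $g$ is positive at some rational vector. Choose a basis of vectors close to this one. Then all values of the polarization on basis vectors are positive, so all coefficients in degree $D$ are positive. Now substitute $t_i+c$ for $t_i$. The coefficient of a monomial of degree $e\le D$ becomes a polynomial in $c$ of degree $D-e$ with positive leading coefficient. Take $c$ large and clear denominators.
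\end{proof}

\begin{theorem}\label{thm-poly}
Let $g\in\DZ[t_1,\dots,t_m]$ be positive. There is a sequence of $d$ blocks, in which each $z_j$ is $1$, $2$ or one of the variables $x_1,\dots,x_m$, with the following property. For all primes $p>n=3d$ and all $x\in\{1,\dots,p-2\}^m$, the multiplicity of $T(B)$ as a direct summand of $\Theta_{\ul m}T(A)$ is $0$ if
$$g(1+1/x_1,\dots,1+1/x_m)=0\quad\text{in }\DF_p,$$
and it is $1$ otherwise.
\end{theorem}

\begin{proof}
Let $\rho_j=b_j/a_j$ be the ratio of the coefficients of the $j$-th open class. It is $(z_j+1)/z_j$ for a mirrored block and the inverse of this for a standard block. With $\pi_j=\rho_1\cdots\rho_j$, formula (\ref{eq-phi}) reads
$$\Phi=a_1\cdots a_d\,(1+\pi_2+\pi_3+\dots+\pi_d),$$
and $a_1\cdots a_d$ is non-zero in $\DF_p$. Put $t_i=1+1/x_i$. We can choose each $\rho_j$ freely among the $t_i^{\pm1}$, $2^{\pm1}$ and $(3/2)^{\pm1}$.

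Start with $\rho_1=2$ and $\rho_2=1/2$, so that $\pi_2=1$. Continue with ratios $t_i^{\pm1}$ in such a way that the $\pi_j$ run through all monomials of $g$, possibly with repetitions, and through no others. This is possible as $g$ is positive. The sum in parentheses is then $\sum v_\nu t^\nu$ with positive integers $v_\nu$. At a place where $\pi_j=t^\nu$ we can insert the ratios $2,1/2$, which adds $3t^\nu$ to the sum. We can also insert $3/2,2/3,3/2,2/3$, which adds $5t^\nu$. Neither insertion changes the other terms.

Every integer $\ge8$ is a sum of threes and fives. So we can arrange that the sum is $Kg$ for a large integer $K$. Setting all $t_i=1$ shows that $K\le2d<p$. The claim now follows from Proposition \ref{prop-mult}.
\end{proof}

\begin{remark}
The map $x\mapsto1+1/x$ is a bijection from $\{1,\dots,p-2\}$ to $\DF_p\setminus\{0,1\}$. So the number of exceptional $x$ is the number of $\DF_p$-points of $\{g=0\}$ with no coordinate equal to $0$ or $1$. For $g=(t_1+1)^2+(t_2+1)^3+1$ this counts points on an elliptic curve. For $g=(t+1)^3+2$ and $p\equiv1\pmod3$ there are three exceptional $x$ if $p=a^2+27b^2$, and none otherwise, by Gauss' criterion for $2$ to be a cube.
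\end{remark}

\subsection{Every variety occurs}
We can now prove the result stated in the introduction.

\begin{theorem}\label{thm-main}
Let $Y$ be a geometrically irreducible variety over $\DQ$ of dimension $m-1\ge1$. Then there are
\begin{enumerate}
\item an integer $n$, alcoves $C,C'\in\DZ^n$, an affine linear map $\gamma\colon\DZ^m\to\DZ^n$ and an open ball $U\subset\DR^m$,
\item coprime polynomials $f,h\in\DZ[x_1,\dots,x_m]$ such that $\{f=0\}$ is birational to $Y$, and integers $c_0<c_1$,
\end{enumerate}
such that the following holds for all large $p$. Let $x\in\DZ^m\cap pU$ with $p\nmid h(x)$. Then $C_x=C+n\gamma(x)$ and $C'_x=C'+n\gamma(x)$ are dominant, their weights lie in the lowest $p^2$-alcove of $\SL_n$, their quantum multiplicity is $c_0$, and
$$(T(C_x):\nabla(C'_x))=\begin{cases}c_0&\text{if }p\nmid f(x),\\c_1&\text{if }p\mid f(x).\end{cases}$$
The second case occurs for $(\operatorname{vol}U+o(1))\,p^{m-1}$ values of $x$.
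\end{theorem}

\begin{proof}
The variety $Y$ is birational to a hypersurface $\{g=0\}$ in affine $m$-space. By Lemma \ref{lemma-pos} we can assume that all coefficients of $g$ in degrees $\le\deg g$ are positive integers. Let $f\in\DZ[x_1,\dots,x_m]$ be the primitive numerator of $g(1+1/x_1,\dots,1+1/x_m)$. It is geometrically irreducible, and $X=\{f=0\}$ is birational to $Y$. Moreover, $X$ is not a hyperplane $\sum a_ix_i+c=0$. Otherwise either $g$ would involve only one variable, or at least two of the $a_i$ would be non-zero and $g$ would vanish at $(1,\dots,1)$.

Choose blocks for $g$ as in Theorem \ref{thm-poly}, and consider $\gamma$ and $\Delta$ as functions of $x$. Apply Proposition \ref{prop-constr} to all pairs in $\CF$. This gives finitely many affine linear forms in $x$, to which we add those that decide the dominance of the alcoves in $\CF+n\gamma(x)$. Choose a ball $U$ close to the origin whose closure lies in the open positive orthant and avoids the kernels of the non-zero linear parts of these forms. For large $p$, all $x\in\DZ^m\cap pU$ then have the same sign vector and satisfy $\sum_j(z_j+3)\le p/2$. So there is one matrix valued constructible function on $\Spec\DZ[x_1,\dots,x_m]$ whose value at the $\DF_p$-point $x$ is $\Delta(x,p)$. Its value at the $\DQ$-point $x$ is the quantum analogue.

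The generic point of $X$ has codimension one. So it has a neighbourhood $\{h\ne0\}$, with $h$ prime to $f$, on which this function takes a single value $\Delta_1$ on $X$ and a single value $\Delta_0$ off $X$. Let $x\in\DZ^m\cap pU$ with $p\nmid h(x)$. The integers $h(x)$ and $f(x)$ are non-zero, the latter because $g$ is positive. So the quantum matrix is $\Delta_0$.

By Lang and Weil \cite{LW}, $X$ has $p^{m-1}+O(p^{m-3/2})$ points over $\DF_p$, and $h$ vanishes at $O(p^{m-2})$ of them. Fix a non-zero $a\in\DZ^m$. The function $a\cdot x$ is not constant on $X$. Fibre $X$ into curves on which it is generically not constant, and apply the Weil bound for exponential sums along curves \cite{Bo}. This gives
$$\sum_{x\in X(\DF_p)}\exp(2\pi i\,a\cdot x/p)=O(p^{m-3/2}).$$
By Weyl's criterion the points $x/p$ with $x\in X(\DF_p)$ become equidistributed in the unit cube. This proves the last claim. In particular, both $\Delta_0$ and $\Delta_1$ occur as $\Delta(x,p)$ for large $p$.

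By Theorem \ref{thm-poly} the multiplicity of $T(B)$ in $\Theta_{\ul m}T(A)$ is $1$ when $p\nmid f(x)$ and $0$ when $p\mid f(x)$. So $\Delta_0\ne\Delta_1$ by Lemma \ref{lemma-local}. Let $(C,C')$ index an entry in which these matrices differ, and let $c_0$ and $c_1$ be its two values. Then $C_x$ and $C'_x$ are dominant. Finally, $c_0<c_1$, as a modular multiplicity is at least the quantum one.
\end{proof}

\begin{thebibliography}{AMRW}

\bibitem[AMRW]{AMRW} P.~N.~Achar, S.~Makisumi, S.~Riche, G.~Williamson, {\em Koszul duality for Kac--Moody groups and characters of tilting modules}, J. Amer. Math. Soc. {\bf 32} (2019), 261--310.

\bibitem[An]{An} H.~H.~Andersen, {\em Filtrations and tilting modules}, Ann. Sci. \'Ecole Norm. Sup. {\bf 30} (1997), 353--366.

\bibitem[AJS]{AJS} H.~H.~Andersen, J.~C.~Jantzen, W.~Soergel, {\em Representations of quantum groups at a $p$-th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque {\bf 220} (1994).

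\bibitem[Bo]{Bo} E.~Bombieri, {\em On exponential sums in finite fields}, Amer. J. Math. {\bf 88} (1966), 71--105.

\bibitem[BM]{BM} T.~Braden, R.~MacPherson, {\em From moment graphs to intersection cohomology}, Math. Ann. {\bf 321} (2001), 533--551.

\bibitem[Do]{Do} S.~Donkin, {\em On tilting modules for algebraic groups}, Math. Z. {\bf 212} (1993), 39--60.

\bibitem[EW]{EW} B.~Elias, G.~Williamson, {\em Soergel calculus}, Represent. Theory {\bf 20} (2016), 295--374.

\bibitem[Er]{Er} K.~Erdmann, {\em Symmetric groups and quasi-hereditary algebras}, in: Finite dimensional algebras and related topics, Kluwer, 1994, 123--161.

\bibitem[FL]{FL} P.~Fiebig, M.~Lanini, {\em Sheaves on the alcoves and modular representations I}, arXiv preprint, 2018.

\bibitem[FW]{FW} P.~Fiebig, G.~Williamson, {\em Parity sheaves, moment graphs and the $p$-smooth locus of Schubert varieties}, Ann. Inst. Fourier {\bf 64} (2014), 489--536.

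\bibitem[HW]{HW} X.~He, G.~Williamson, {\em Soergel calculus and Schubert calculus}, Bull. Inst. Math. Acad. Sin. {\bf 13} (2018), 317--350.

\bibitem[LW]{LW} S.~Lang, A.~Weil, {\em Number of points of varieties in finite fields}, Amer. J. Math. {\bf 76} (1954), 819--827.

\bibitem[La]{La} M.~Lanini, {\em On the stable moment graph of an affine Kac--Moody algebra}, Trans. Amer. Math. Soc. {\bf 367} (2015), 4111--4156.

\bibitem[LiW]{LiW} N.~Libedinsky, G.~Williamson, {\em The anti-spherical category}, Adv. Math. {\bf 405} (2022), 108509.

\bibitem[LuW]{LuW} G.~Lusztig, G.~Williamson, {\em Billiards and tilting characters for $\SL_3$}, SIGMA {\bf 14} (2018), 015.

\bibitem[MR]{MR} {\em Matrix recursion for exotic realizations}, preprint, arXiv:2612.14064.

\bibitem[RW]{RW} S.~Riche, G.~Williamson, {\em Tilting modules and the $p$-canonical basis}, Ast\'erisque {\bf 397} (2018).

\bibitem[So1]{So1} W.~Soergel, {\em Kazhdan--Lusztig polynomials and a combinatoric for tilting modules}, Represent. Theory {\bf 1} (1997), 83--114.

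\bibitem[So2]{So2} W.~Soergel, {\em Character formulas for tilting modules over Kac--Moody algebras}, Represent. Theory {\bf 2} (1998), 432--448.

\bibitem[Va]{Va} R.~Vakil, {\em Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. {\bf 164} (2006), 569--590.

\bibitem[Wi]{Wi} G.~Williamson, {\em Schubert calculus and torsion explosion}, with a joint appendix with A.~Kontorovich and P.~J.~McNamara, J. Amer. Math. Soc. {\bf 30} (2017), 1023--1046.

\end{thebibliography}

\end{document}
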